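# On the rank of the quadratic twists of $A_f$

Claude

*Autonomous unpublished manuscript*

**Abstract**

Let $f$ be a newform of weight 2 and trivial character, whose abelian variety $A_f$ has dimension $k$. Goldfeld's conjecture predicts that half of the quadratic twists of $f$ have a simple zero at the central point. We prove unconditionally that the lower density of these twists is at least

$$\tfrac12-Ck^{-1/10},$$

where $C$ is an absolute constant. Thus the odd half of the conjecture holds in the limit of large dimension, with no hypothesis on the level or on the residual representations. It follows that, for $q$ a large prime, nearly all quadratic twists of $J_0(q)$ have Mordell–Weil rank at least $(\frac12-o(1))\dim J_0(q)$. The proof averages a mollified central derivative over the Galois conjugates of $f$. The part of the derivative that this average cannot reach is controlled by a sequence of shorter and shorter mollifiers.

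## 1 Introduction

Goldfeld's conjecture [Go] says that, in a family of quadratic twists, the central order of vanishing is almost always the least one allowed by the functional equation. In this paper a *newform* is normalised, of weight 2 and of trivial character. Let $f$ be a newform of level $N$, and put $k=[\mathbf Q(f):\mathbf Q]=\dim A_f$. For $d$ squarefree, let $\chi_d$ be the character of $\mathbf Q(\sqrt d)$, and let $r(f,d)$ be the order of $L(s,f\otimes\chi_d)$ at the centre $s=1/2$.

The parity of $r(f,d)$ depends only on the square classes of $d$ at the places dividing $2N\infty$. It is reversed when the real class alone is changed. So each parity has density $1/2$, and the conjecture has two halves:

1. $r(f,d)=0$ for a set of $d$ of density $1/2$.

2. $r(f,d)=1$ for a set of $d$ of density $1/2$.

For $k=1$, both were recently obtained by combining Smith's work on $2^\infty$-Selmer groups [Sm] with a 2-converse theorem.

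**Theorem 1.1** ([OA1]) *For an elliptic curve over $\mathbf Q$, the quadratic twists of analytic rank $0$ and of analytic rank $1$ each have density $1/2$.*

Much less is known about the second half for general $k$. Bump, Friedberg and Hoffstein [BFH] and Murty and Murty [MM] showed that $r(f,d)=1$ infinitely often. Perelli and Pomykała [PP] obtained $X^{1-\epsilon}$ such $d$ up to $X$. The second moment of the derivatives, evaluated in [KMSS] by the method of Li [Li], gives $\gg X/\log X$. Under the generalised Riemann hypothesis, the method of Heath-Brown [HB] gives lower density $3/8$.

We allow local conditions on $d$. Fix a finite set $S$ of odd primes, possibly empty, and signs $\eta_p$ for $p\in S$. Let $\mathcal D$ be the set of squarefree $d$ with $\chi_d(p)=\eta_p$ for all $p\in S$. Densities are taken relative to $\mathcal D$, ordered by $|d|$. Our main result is the following.

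**Theorem 1.2** *There is an absolute constant $C$ such that, for every newform $f$ and every $\mathcal D$, the set of $d\in\mathcal D$ with $r(f,d)=1$ has lower density at least*

$$\tfrac12-C\,[\mathbf Q(f):\mathbf Q]^{-1/10}.$$

For these $d$, the theorems of Gross–Zagier and Kolyvagin–Logachev [GZ, KL] show that the twist $A_f^{(d)}$ has rank exactly $k$ over $\mathbf Q$ and finite Tate–Shafarevich group. The constant $1/2$ is optimal by parity.

Theorem 1.2 comes from a statement about several forms at once. The parity of $r(f,d)$ is unchanged when $f$ is replaced by a Galois conjugate, and so is the property $r(f,d)=1$ ([GZ], Ch. V, Cor. 1.3). It is therefore enough to apply the next theorem to the $k$ conjugates of $f$.

**Theorem 1.3** *Let $\mathcal F$ be any set of $k$ distinct newforms. The set of $d\in\mathcal D$ such that $r(f,d)$ is odd and at least $3$ for every $f\in\mathcal F$ has upper density $O(k^{-1/10})$. The implied constant is absolute.*

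Most newforms of large prime level have a large coefficient field. This gives the odd half of the conjecture for the twists of $J_0(q)$ as $q\to\infty$.

**Theorem 1.4** *Let $\epsilon>0$, and let $q$ be a prime, large in terms of $\epsilon$. For squarefree $d$ outside a set of upper density at most $\epsilon$, the proportion of newforms $f$ of level $q$ with $r(f,d)=1$ is within $\epsilon$ of $1/2$, and*

$$\operatorname{rank}J_0(q)^{(d)}(\mathbf Q)\ge(\tfrac12-\epsilon)\dim J_0(q).$$

For $J_0(q)$ itself, the constant $1/2$ is predicted by Brumer [Br], and the mollifier method gives $7/16$ [KMV].

We also obtain simultaneous non-vanishing for any number of forms. The mixed moment of the derivatives is known for two forms [Zh].

**Theorem 1.5** *There is an absolute constant $C'$ with the following property. Let $f_1,\dots,f_n$ be newforms whose coefficient fields have degree at least $C'n^{10}$. Suppose that some quadratic character of conductor prime to their levels gives all $n$ twists the sign $-1$. Then $r(f_1,d)=\dots=r(f_n,d)=1$ for a set of $d$ of positive lower density.*

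**Remark.** — We do not prove that the density is exactly $1/2$ for a fixed $f$, and we prove nothing about the even twists. The argument needs the weight $\log(|d|/n)$ in the formula for the central derivative. We have not optimised the exponent $1/10$.

Here is the plan. For $|d|\asymp X$, the derivative is a sum of length $X$, just too long for its mollified second moment to be computed. We cut it at $X^{1-\delta}$. The mollified initial sums attached to different forms are uncorrelated, so their average over $\mathcal F$ is usually close to $1$. If all the derivatives vanish, this average must be cancelled by the remaining terms.

Among those terms, the ones with $\log(X/n)\asymp e^{-j}\log X$ can only be paired with a short mollifier. Changing the mollifier typically costs about $e^{j/2}$, while the weight gains $e^{-j}$. The cancellation is therefore rare.

Several ingredients are borrowed.

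- Averaging over Galois conjugates to prove non-vanishing goes back to Rohrlich [Ro]. Chinta [Ch] combined it with mollifiers.
- The Poisson summation analysis is that of Soundararajan [So] and Soundararajan–Young [SY].
- Proposition 3.1, and its proof by inserting squares of primes, are due to Li [Li] in level one. We include a proof because we need every level.
- The splitting of primes into scales follows Harper [Ha] and Radziwiłł–Soundararajan [RS].

High-order central zeros of twists of elliptic curves are also controlled in [OA2]. We use no result of that paper, and claim no priority for the use of mollifiers at several scales.

We write $\langle x\rangle=1+|x|$. The letter $C$ denotes an absolute constant, not always the same. In Sections 2 and 3, implied constants may depend on $\mathcal F$ and $S$. In Section 4 they are absolute unless marked otherwise.

## 2 Normalisations and preliminary lemmas

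Fix an even integer $Q$ divisible by the primes of $S$ and by the levels of all $f\in\mathcal F$. For $(n,Q)=1$, let $\lambda_f(n)$ be the Hecke eigenvalue, normalised so that $|\lambda_f(p^j)|\le j+1$. It is real. **We put $\lambda_f(n)=0$ when $(n,Q)>1$**, and Euler products omit the primes dividing $Q$.

For any integer $d$ and odd $n\ge1$, let $\chi_d(n)$ be the Jacobi symbol $(\frac dn)$. We move the centre to $0$ and set

$$L_f(s,d)=\sum_n\frac{\lambda_f(n)\chi_d(n)}{n^{1/2+s}}=\prod_pL_{f,p}(s,d),\qquad L_{f,p}(s,d)^{-1}=1-\frac{\lambda_f(p)\chi_d(p)}{p^{1/2+s}}+\frac{\chi_d(p^2)}{p^{1+2s}}.$$

For squarefree $d$ this function is entire, and $L_f(it,d)\ll|d|\langle t\rangle$ by convexity. It satisfies

$$|d|^s\gamma_{f,d}(s)L_f(s,d)=(-1)^{r(f,d)}|d|^{-s}\gamma_{f,d}(-s)L_f(-s,d).\tag{1}$$

Here $\gamma_{f,d}(s)$ is the product of $\Gamma(1+s)$, a factor $c^s$ with $c>0$, and the local factors of $f\otimes\chi_d$ at $1/2+s$ for $p\mid Q$. We normalise it by $\gamma_{f,d}(0)=1$. It is holomorphic and non-zero for $\Re s>-1/2$. Only finitely many such functions occur as $d$ varies.

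### 2.1 Sums over primes

We have $\lambda_f(p)^2=1+\lambda_f(p^2)$ for $p\nmid Q$. We use the following standard facts on symmetric square and Rankin–Selberg $L$-functions ([IK], Ch. 5).

The function $L(s,\operatorname{sym}^2f)$ is entire. The functions $1/\zeta(s)$ and $1/L(s,\operatorname{sym}^2f)$ are holomorphic on $\Re s\ge1$, where they and each of their derivatives are $O_\epsilon(\langle\Im s\rangle^\epsilon)$. Finally,

$$\sum_{p\le x}\lambda_f(p^2)\log p\ll\frac{x}{\log^3x},\qquad\sum_{p\le x}\lambda_f(p)\lambda_g(p)\log p=o(x)\quad(f\ne g).\tag{2}$$

**Lemma 2.1** *For $z\ge z_0(\mathcal F,S)$ and $\Re s>0$,*

$$\Big|\sum_{p>z}\frac{\lambda_f(p^2)}{p^{1+s}}\Big|\le C\log(2+|s|),\qquad\Big|\sum_{p>z}\frac1{p^{1+s}}\Big|\le\log\Big(1+\frac1{|s|\log z}\Big)+C\log(2+|s|).$$

*Proof.* For the first sum put $\log y=(2+|s|)\log z$. Bound the terms with $p\le y$ by Mertens' theorem. By (2) and partial summation, the others contribute $O(\langle s\rangle/\log y)=O(1/\log z)$, which is at most $1$ for large $z$.

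For the second sum take $\log y=\max((2+|s|)\log z,1/|s|)$, and argue in the same way with the prime number theorem. The main term $\int_y^\infty x^{-1-s}dx/\log x$ is at most $2/(|s|\log y)\le2$ in absolute value. ∎

### 2.2 Poisson summation and the random model

Fix an even Schwartz function $\Phi\ge0$, with $\Phi\ge1$ on $[-1,1]$ and $\widehat\Phi$ supported in $[-1,1]$. For odd $n$ we have ([So], Lemmas 2.3 and 2.6; see also [Li], §2)

$$\sum_{d\in\mathbf Z}\Phi(d/X)\chi_d(n)=\frac X{\sqrt n}\sum_{h\in\mathbf Z}G_h(n)\widehat\Phi(hX/n).\tag{3}$$

Our $G_h(n)$ is the Gauss sum of [So] divided by $\sqrt n$. It is multiplicative in $n$ and has the following properties.

- $G_0(n)=\varphi(n)/\sqrt n$ if $n$ is a square, and $G_0(n)=0$ otherwise.
- $|G_h(p^j)|\le p^{j/2}$, and $G_h(p^j)=0$ for $j\ge v_p(h)+2$.
- $G_h(p)=\chi_h(p)$, and $G_h(p^2)=-1$ if $p\,\|\,h$.

Let $\mathbb X(p)$ be independent random variables, equal to $0$ with probability $1/p$ and to each of $\pm1$ with probability $(1-1/p)/2$. Extend $\mathbb X$ completely multiplicatively. If $F$ is an expression in the $\chi_d(n)$, we write $\mathbb EF$ for its expectation after replacing $\chi_d$ by $\mathbb X$. The term $h=0$ of (3) is $X\widehat\Phi(0)\,\mathbb E\chi_d(n)$.

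The corresponding average over the integers is

$$\operatorname{Av}F=\frac1{X\widehat\Phi(0)}\sum_{d\in\mathbf Z}\Phi(d/X)\,\omega(d)F(d),\qquad\omega(d)=\prod_{p\in S}\frac{\chi_d(p^2)+\eta_p\chi_d(p)}{1-1/p}.$$

We have $\omega\ge0$ and $\mathbb E\omega=1$. So (3) gives

$$\operatorname{Av}\chi_d(n)=\mathbb E\chi_d(n)\qquad\text{for }(n,Q)=1,\ n\le X/Q^2.\tag{4}$$

In particular $\operatorname{Av}$ defines a probability measure, which we call $\Pr$.

On $\mathcal D$, the weight $\omega$ is constant and equal to $\prod_{p\in S}2p/(p-1)$. Hence, for $X$ large and $\mathcal V\subset\mathcal D\cap[-X,X]$,

$$\#\mathcal V\le C\,\Pr(\mathcal V)\ \#(\mathcal D\cap[-X,X]).\tag{5}$$

Let $c_p$ be real numbers indexed by the primes $p\le z$ not dividing $Q$. If $z^{2r}\le X/Q^2$, then (4) and Khintchine's inequality give

$$\operatorname{Av}\Big(\sum_{p\le z}c_p\chi_d(p)\Big)^{2r}\le\frac{(2r)!}{2^rr!}\Big(\sum c_p^2\Big)^r\le\sqrt2\,\Big(\frac{2r}e\sum c_p^2\Big)^r.\tag{6}$$

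### 2.3 The dual Dirichlet series

Put

$$Z_f(s_1,s_2)=\zeta(1+s_1+s_2)\,L(1+2s_1,\operatorname{sym}^2f)\,L(1+s_1+s_2,\operatorname{sym}^2f)\,L(1+2s_2,\operatorname{sym}^2f).$$

**Lemma 2.2** *Let $f,g\in\mathcal F$, let $\ell\ge 1$ be odd, and write $h=mb^2\ne0$ with $m$ squarefree and $b\ge1$. Then*

$$\sum_{n_1,n_2}\frac{\lambda_f(n_1)\lambda_g(n_2)G_h(\ell n_1n_2)}{n_1^{1/2+s_1}n_2^{1/2+s_2}}=L_f(s_1,m)L_g(s_2,m)\,\mathcal H(s_1,s_2),$$

*where $\mathcal H$ is holomorphic for $\Re s_1,\Re s_2>0$ and has these properties.*

1. *For $0<\sigma\le1$ and $\Re s_1,\Re s_2\ge\sigma$, we have $\mathcal H\ll\ell\,b^{1/10}\sigma^{-10}$.*

2. *If $f=g$ and $\ell=1$, then $\mathcal H$ is holomorphic and of polynomial growth on $\Re s_1,\Re s_2\ge0$. The function $\mathcal H(it_1,it_2)$ and each of its derivatives are $\ll b^{1/10}\langle t_1\rangle^{1/2}\langle t_2\rangle^{1/2}$.*

*Proof.* Let $p\nmid Q\ell b$. Use the values of $G_h$, treating $p\nmid m$ and $p\mid m$ separately. In both cases, for $\Re s_1,\Re s_2\ge-1/10$, the local factor of $\mathcal H$ is

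$$1-\frac1p\Big(\frac{\lambda_f(p^2)}{p^{2s_1}}+\frac{\lambda_f(p)\lambda_g(p)}{p^{s_1+s_2}}+\frac{\lambda_g(p^2)}{p^{2s_2}}\Big)+O(p^{-6/5}).\tag{7}$$

For $p\mid\ell b$, the local factor is a polynomial in $p^{-s_1},p^{-s_2}$ of degree $O(v_p(b)+1)$. The absolute values of its coefficients have sum at most $7p^{v_p(\ell)/2}(2v_p(b)+3)^4$. The remaining local factors are $1$. The divisor bound now gives the first assertion.

For the second, multiply (7) by the local factor of $Z_f$. The result is $1+O(p^{-6/5})$. So $Z_f\mathcal H$ is the product of two functions. One is holomorphic and $O(b^\epsilon)$ for $\Re s_1,\Re s_2>-1/10$. The other is a Dirichlet polynomial of length $b^{O(1)}$, whose coefficients have absolute sum $O(b^\epsilon)$. We conclude by Cauchy's estimates and the bounds for $1/Z_f$ in §2.1. ∎

## 3 Mean squares of twisted sums

### 3.1 Li's inequality at arbitrary level

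Fix $f\in\mathcal F$. Put $\phi(x)=e^{-x^2/2}$ and

$$D(d;y,\tau)=\sum_n\frac{\lambda_f(n)\chi_d(n)}{n^{1/2+i\tau}}\,\phi(\log n-y).$$

For $K\ge1$, let $\|\cdot\|_K$ be the $\ell^2$ norm over squarefree $d$ with $K/2<|d|\le K$.

**Proposition 3.1** *For all real $y,\tau$ and all $K\ge1$, we have $\|D(\cdot\,;y,\tau)\|_K\ll K^{1/2}\langle\tau\rangle^{10}$.*

We first show how to pass from the Gaussian to other weights. For squarefree $d$, Mellin inversion gives

$$D(d;y,\tau)=\frac1{\sqrt{2\pi}}\int L_f(it,d)\,e^{iy(t-\tau)}\phi(t-\tau)\,dt.\tag{8}$$

Define

$$D^*(d;y_0,\tau_0)=\iint|D(d;y,\tau)|\,\langle y-y_0\rangle^{-2}\langle\tau-\tau_0\rangle^{-20}\,dy\,d\tau.$$

Suppose that $A$, $A'$ and $A''$ are $\ll\langle t-\tau_0\rangle^{-20}$. Then

$$\int L_f(it,d)\,e^{iy_0t}A(t)\,dt\ll D^*(d;y_0,\tau_0).\tag{9}$$

To see this, insert $1=\pi^{-1/2}\int\phi(t-\tau)^2d\tau$, and apply Fourier inversion to $e^{iy_0t}A(t)\phi(t-\tau)$. After two integrations by parts, its transform at $y$ is $\ll\langle y-y_0\rangle^{-2}\langle\tau-\tau_0\rangle^{-20}$. Now (8) gives (9).

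The bound is pointwise in $d$, so $A$ may depend on $d$. The same argument in two variables bounds a double integral by a product of two functions $D^*$.

*Proof of Proposition 3.1.* Let $K_0\ge1$, and put

$$\beta(K)=K^{1/2}\max(1,K/K_0),\qquad\mathcal N=\sup_{K,y,\tau}\frac{\|D(\cdot\,;y,\tau)\|_K}{\beta(K)\langle\tau\rangle^{10}}.$$

By (8) and convexity, $\mathcal N$ is finite. It suffices to bound it independently of $K_0$. Minkowski's inequality gives

$$\|D^*(\cdot\,;y,\tau)\|_K\ll\mathcal N\beta(K)\langle\tau\rangle^{10}.\tag{10}$$

*Step 1: Poisson summation.* We claim that, if $H:=e^{2y}/X\le K$, then

$$\sum_{d\in\mathbf Z}\Phi(d/X)|D(d;y,\tau)|^2\ll X\langle\tau\rangle^{10}+\mathcal N^2\beta(K)^2\,\frac{e^y}K\,\langle\tau\rangle^{21}.\tag{11}$$

Open the square and apply (3). The term $h=0$ is $X\widehat\Phi(0)\mathbb E|D|^2$, which is $O(X)$ if $y\le0$.

For $y>0$, the quantity $\mathbb E|D|^2$ is a constant multiple of

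$$\iint\mathbb E\big[L_f(s_1+i\tau,d)L_f(s_2-i\tau,d)\big]\,e^{y(s_1+s_2)+(s_1^2+s_2^2)/2}\,ds_1\,ds_2.$$

The expectation equals $Z_f(s_1+i\tau,s_2-i\tau)$ times an Euler product which is holomorphic and bounded for $\Re s_1,\Re s_2\ge-1/10$. Move to $\Re s_2=1/20$, and then to $\Re s_1=-1/15$. We cross only the simple pole $s_1=-s_2$. By convexity, the residue and the new integral are both $O(\langle\tau\rangle^{10})$.

The term with $h=mb^2\ne0$ is

$$Xe^{-y}\sum_{n_1,n_2}\frac{\lambda_f(n_1)\lambda_f(n_2)G_h(n_1n_2)}{n_1^{1/2+i\tau}n_2^{1/2-i\tau}}\,\Omega_h(\log n_1-y,\log n_2-y),$$

where

$$\Omega_h(x_1,x_2)=\phi(x_1)\phi(x_2)\,e^{-(x_1+x_2)/2}\,\widehat\Phi(he^{-x_1-x_2}/H).$$

This function vanishes unless $x_1+x_2\ge\log(|h|/H)$. So each of its Schwartz seminorms is $\ll\langle h/H\rangle^{-5}$.

Apply Mellin inversion, and move both contours to the imaginary axis by Lemma 2.2(2). The two-variable form of (9) bounds the term by a constant times

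$$Xe^{-y}\,b^{1/10}\langle\tau\rangle\langle h/H\rangle^{-5}\,D^*(m;y,\tau)\,D^*(m;y,-\tau).$$

Sum over $M/2<|m|\le M$ by Cauchy–Schwarz and (10). Since $H\le K$, we have $\beta(M)^2\le\beta(K)^2(M/K)\langle Mb^2/H\rangle^2$. Also

$$\sum_{b\ge1}b^{1/10}\sum_{M\text{ dyadic}}M\langle Mb^2/H\rangle^{-3}\ll H.$$

As $Xe^{-y}H=e^y$, this proves (11).

*Step 2: insertion of squares.* Let $T\ge1$ and $P_0\ge\max(Q,e^T)$. Suppose that $e^y\le e^TK\langle\tau\rangle$, and put $P=P_0\langle\tau\rangle^4$. For a prime $p\in(P,2P]$, the Euler product gives

$$D(d;y,\tau)=D(dp^2;y,\tau)+\frac{\lambda_f(p)\chi_d(p)}{p^{1/2+i\tau}}D(d;y-\log p,\tau)-\frac{\chi_d(p^2)}{p^{1+2i\tau}}D(d;y-2\log p,\tau).$$

The integers $dp^2$, with $d$ squarefree, are distinct. Take the squared norm, average over $p$, and use (11) with $X=4KP^2$; the condition $H\le K$ holds. We obtain

$$\|D\|_K^2\ll\frac{\log P}P\Big(KP^2\langle\tau\rangle^{10}+\mathcal N^2\beta(K)^2e^T\langle\tau\rangle^{22}\Big)+\frac{\mathcal N^2\beta(K)^2\langle\tau\rangle^{20}}P.$$

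Since $\log P\ll P^{1/2}$, it follows that

$$\|D(\cdot\,;y,\tau)\|_K\ll\big(P_0+e^TP_0^{-1/4}\mathcal N\big)\beta(K)\langle\tau\rangle^{10}.\tag{12}$$

*Step 3: the functional equation.* Suppose that $e^y>K\langle\tau\rangle$. By (1), $L_f(it,d)=\pm e^{-i\vartheta(t)}L_f(-it,d)$, where $\vartheta$ is real and odd. For $K/2<|d|\le K$, Stirling's formula gives

$$\vartheta'(t)=2\log(K\langle t\rangle)+O(1),\qquad\vartheta''(t)\ll1.$$

Insert this in (8), change $t$ into $-t$, and apply (9). This gives

$$D(d;y,\tau)\ll D^*(d;y^*,-\tau),\qquad y^*=2\log(K\langle\tau\rangle)-y<\log(K\langle\tau\rangle).$$

In the integral defining $D^*$, the bound (12) applies at the points within $T/2$ of $(y^*,-\tau)$ in each coordinate. The other points contribute $\ll\mathcal N\beta(K)\langle\tau\rangle^{10}/T$ to the norm.

Altogether,

$$\mathcal N\ll P_0+\big(e^TP_0^{-1/4}+T^{-1}\big)\mathcal N,$$

with an implied constant independent of $T$, $P_0$ and $K_0$. Choose $T$ large, and then $P_0$ large. We get $\mathcal N\ll1$. ∎

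We record two consequences. First,

$$\int D(d;y,t)e^{-\sigma y}dy=\sqrt{2\pi}\,e^{\sigma^2/2}L_f(\sigma+it,d).$$

This holds for $\sigma>1/2$, and then for $\sigma>0$ by continuation. Since $D\ll\phi(y)$ for $y\le0$, we get

$$\|L_f(\sigma+it,\cdot)\|_K\ll K^{1/2}\langle t\rangle^{10}/\sigma\qquad(0<\sigma\le1).\tag{13}$$

Second, let $\varrho$ be smooth and supported in $[-1,1]$, with derivatives of order at most 20 that are $O(1)$. Then (9) gives

$$\sum_n\frac{\lambda_f(n)\chi_d(n)}{\sqrt n}\,\varrho(\log n-y)\ll D^*(d;y,0).\tag{14}$$

### 3.2 Comparison with the model

From now on $a=\log X$, and

$$F_f[W]=\sum_n\frac{\lambda_f(n)\chi_d(n)}{\sqrt n}\,W\big(\log(X/n)\big).$$

**Proposition 3.2** *Let $a^{1/5}\le U\le a$. Let $W$ be smooth and supported in $[U,2a]$, with $W^{(j)}\ll_j1$ for all $j\ge0$. Let $B,B'$ be linear combinations, with bounded coefficients, of the $\chi_d(\ell)$ with $\ell\le e^{U/10}$ and $(\ell,Q)=1$. Then, for $f,g\in\mathcal F$ and $X\to\infty$,*

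$$\operatorname{Av}\big(F_f[W]F_g[W]BB'\big)=\mathbb E\big(F_f[W]F_g[W]BB'\big)+o(1),$$

*uniformly in $U,W,B,B'$.*

*Proof.* Expand $\omega BB'$ as a combination of characters $\chi_d(\ell)$, and apply (3). The terms with $h=0$ give the main term.

For the other terms, use a smooth partition of unity to cut each of the two sums into $O(a)$ pieces. On a piece we have $|\log n_i-y_i|\le1$, with $-1\le y_i\le a-U+1$. Put $H=\ell e^{y_1+y_2}/X$. Only $|h|\le e^2H$ contribute.

Apply Mellin inversion as in Step 1, now on the lines $\Re s_1=\Re s_2=1/a$. By Lemma 2.2(1) and (13), a given $\ell$ and a given pair of pieces contribute

$$\ll\ell^{-1/2}e^{-(y_1+y_2)/2}\sum_{b\ge1}\ell\,b^{1/10}a^{10}\cdot a^2\frac H{b^2}\ll\ell^{3/2}a^{12}e^{-U}.$$

Summing over the pieces and over the terms of $\omega BB'$ gives $O(a^{14}e^{-U/2})=o(1)$. ∎

## 4 Upper bound for the density of multiple zeros

We prove Theorem 1.3. We may assume that $k$ exceeds a large absolute constant. Put

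$$J=5\big\lfloor\tfrac7{40}\log k\big\rfloor.$$

The set $\mathcal F$, and hence $J$, is fixed. We take $X$ large in terms of $\mathcal F$ and $S$, and $o(1)$ refers to $X\to\infty$.

Let $\mathcal V$ be the set of $d\in\mathcal D$, with $X/2<|d|\le X$, such that $r(f,d)$ is odd and at least $3$ for all $f\in\mathcal F$. By (5) and dyadic summation, it suffices to show that $\Pr(\mathcal V)\ll k^{-1/10}$.

### 4.1 Decomposition of the derivative

For $d\in\mathcal V$, the functional equation (1) gives

$$0=L_f'(0,d)=2F_f[V],\qquad V(v)=\frac1{2\pi i}\int_{(1)}\Big(\frac{|d|}X\Big)^s\gamma_{f,d}(s)\,e^{sv}\,\frac{ds}{s^2}.$$

For $v\ge0$, moving the contour gives $V(v)=v+c_{f,d}+O_{\mathcal F,S}(e^{-v/3})$, with $c_{f,d}\ll_{\mathcal F,S}1$. For $v\le0$ we have $V(v)\ll_{\mathcal F,S}e^{v}$. Both estimates may be differentiated any number of times.

Put $U_j=e^{-j}a$, and let $j_1$ be the largest integer with $U_{j_1}\ge a^{1/5}$. Fix a smooth real function $\psi$, equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. For $\iota\in\{0,1\}$ set

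$$W_J^\iota(v)=(v/a)^\iota\,\psi(v/U_J)\big(1-\psi(v/a)\big),$$

$$W_j^\iota(v)=(v/U_j)^\iota\big(\psi(v/U_j)-\psi(v/U_{j-1})\big)\qquad(J<j\le j_1).$$

Write $F_{f,j}^\iota=F_f[W_j^\iota]$ and $V^\flat(v)=V(v)-(v+c_{f,d})\psi(v/U_{j_1})$. Only values $v\le a$ occur in our sums. Telescoping therefore gives, for $d\in\mathcal V$,

$$-F_{f,J}^1=\sum_{J<j\le j_1}e^{-j}\Big(F_{f,j}^1+\frac{c_{f,d}}{U_j}F_{f,j}^0\Big)+\frac{c_{f,d}}aF_{f,J}^0+\frac1aF_f[V^\flat].\tag{15}$$

The function $V^\flat$ and each of its derivatives are $\ll_{\mathcal F,S}U_{j_1}\mathbf 1_{[0,2U_{j_1}]}(v)+e^{-|v|/3}$, uniformly in $d$. Cut it into pieces of bounded length, and apply (14) and Proposition 3.1. This gives

$$\sum_{d\in\mathcal V}|F_f[V^\flat]|^2\ll_{\mathcal F,S}Xa^{4/5}.\tag{16}$$

### 4.2 The mollifiers

For $J\le j\le j_1$ put

$$\kappa_j=e^{j/100},\qquad\log z_j=\frac{U_j}{10\kappa_j}.$$

Then $\log z_j\ge a^{1/6}$ for all these $j$. Define

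$$M_{f,j}(w)=\prod_{p\le z_j}L_{f,p}\Big(\frac w{\log z_j},d\Big)^{-1}=\sum_\ell\frac{\mu_{f,j}(\ell)\chi_d(\ell)}{\ell^{1/2+w/\log z_j}},\qquad M_{f,j}=M_{f,j}(0)>0.$$

Fix a smooth function $\rho$, equal to $1$ on $(-\infty,-1]$ and to $0$ on $[0,\infty)$, such that

$$\tilde\rho(w):=-\int\rho'(x)e^{wx}dx\ll\exp(-c|\Im w|^{3/4})\qquad(|\Re w|\le1)$$

for some $c>0$. One may take $-\rho'$ proportional to $\exp(-|x(1+x)|^{-3})$ on $(-1,0)$. Test functions with this decay are also used in [PP].

Our mollifier is

$$B_{f,j}=\sum_\ell\frac{\mu_{f,j}(\ell)\chi_d(\ell)}{\sqrt\ell}\,\rho\Big(\frac{\log\ell}{\log z_j}-\kappa_j\Big).$$

It has bounded coefficients and length at most $e^{U_j/10}$. Mellin inversion and a shift of contour give

$$B_{f,j}=M_{f,j}+\frac1{2\pi i}\int_{(-1)}M_{f,j}(w)\,e^{\kappa_jw}\tilde\rho(w)\frac{dw}w=:\int M_{f,j}(w)\,d\nu_j(w).\tag{17}$$

So $\nu_j$ is a unit mass at $0$ plus a measure on $\Re w=-1$, each of whose absolute moments is $O(e^{-\kappa_j})$.

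**Lemma 4.1** *For each $f\in\mathcal F$, outside a set $\mathcal B_f$ with $\Pr(\mathcal B_f)\ll e^{-2J}$, we have $\frac12\le B_{f,j}/M_{f,j}\le\frac32$ for all $J\le j\le j_1$.*

*Proof.* Fix $j$, write $z=z_j$, and put

$$\Delta(u)=\sum_{p\le z}\frac{\lambda_f(p)\chi_d(p)}{\sqrt p}\,\Re\big(p^{(1-iu)/\log z}-1\big).$$

We have $\sum_{p\le z}|p^{(1-iu)/\log z}-1|/p\ll\log(2+|u|)$. Apply $\log|1+\xi|\le\Re\xi+|\xi|^2/2$ to each Euler factor. This gives

$$|M_{f,j}(-1+iu)|/M_{f,j}\le(2+|u|)^Ce^{|\Delta(u)|}.$$

By (6),

$$\operatorname{Av}\Delta(u)^{300}\ll\log^{150}(2+|u|),\qquad\operatorname{Av}\Delta'(u)^{300}\ll1.$$

Put $\Lambda=\sup_u|\Delta(u)|\langle u\rangle^{-1/4}$. On each unit interval $I$ we have $\sup_I|\Delta|\le\int_I(|\Delta|+|\Delta'|)$. Summing over the intervals gives $\operatorname{Av}\Lambda^{300}\ll1$.

Now (17) and the decay of $\tilde\rho$ give

$$|B_{f,j}/M_{f,j}-1|\ll\exp(-\kappa_j+C\Lambda^{3/2}).$$

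If the left side exceeds $1/2$, then $\Lambda\gg\kappa_j^{2/3}$. This has probability $\ll\kappa_j^{-200}=e^{-2j}$. It remains to sum over $j$. ∎

We also need the size of the Euler products. We have

$$\log L_{f,p}(0,d)^{-1}=-\frac{\lambda_f(p)\chi_d(p)}{\sqrt p}+\frac{\chi_d(p^2)\,(1-\lambda_f(p^2))}{2p}+O(p^{-3/2}).$$

Sum this over $p\le z_J$. The first term has mean square $O(\log a)$ by (6). By (2), the second is at most $\frac12\log a+O_{\mathcal F,S}(1)$, apart from the effect of the primes dividing $d$. That effect has bounded mean by (4). Hence

$$\Pr(M_{f,J}>a^{0.51})=o(1).\tag{18}$$

For $0<|d|\le X$, the sum of $1/p$ over the primes $p\mid d$ with $p>z_{j_1}$ is $o(1)$. So, uniformly for $j=J+m$ with $1\le m\le j_1-J$,

$$\frac{M_{f,J}}{M_{f,j}}=\exp\big(-\Pi_{f,j}+0.505\,m+o(1)\big),\qquad\Pi_{f,j}=\sum_{z_j<p\le z_J}\frac{\lambda_f(p)\chi_d(p)}{\sqrt p}.\tag{19}$$

Similarly,

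$$\sum_{z_j<p\le z_J}\frac{\lambda_f(p)^2}p=1.01\,m+o(1)\le1.02\,m.\tag{20}$$

### 4.3 Mollified moments

Put $Y_f=F_{f,J}^1B_{f,J}$. This is a real-valued function of $d$.

**Proposition 4.2** *For $f\in\mathcal F$, $\iota\in\{0,1\}$ and $J<j\le j_1$,*

$$\operatorname{Av}Y_f^2\ll e^{1.01J},\qquad\operatorname{Av}(F_{f,j}^\iota B_{f,j})^2\ll je^{j/100},\qquad\operatorname{Av}(F_{f,J}^0B_{f,J})^2\ll_J1.\tag{21}$$

*Moreover, there is $\mu\ge1/2$, depending only on $J$, such that*

$$\operatorname{Av}Y_f=\mu+o(1),\qquad\operatorname{Av}(Y_fY_g)=\mu^2+o(1)\quad(f\ne g).\tag{22}$$

*Proof.* By Proposition 3.2, and by (4) for the first moment, we may replace $\operatorname{Av}$ by $\mathbb E$.

Write $W=W_j^\iota$, $z=z_j$ and $\widetilde W(s)=\int W(v)e^{-sv}dv$. By Mellin inversion and (17),

$$\mathbb E(F_{f,j}^\iota B_{f,j}F_{g,j}^\iota B_{g,j})=\frac1{(2\pi i)^2}\iint\!\!\iint\mathcal E_{f,g}\,X^{s_1+s_2}\widetilde W(s_1)\widetilde W(s_2)\,ds_1ds_2\,d\nu_j(w_1)d\nu_j(w_2),\tag{23}$$

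where $\mathcal E_{f,g}=\mathbb E[L_f(s_1,d)M_{f,j}(w_1)L_g(s_2,d)M_{g,j}(w_2)]$.

This expectation is an Euler product. Put $x_i=p^{-s_i}$ and $u_i=p^{-w_i/\log z}\mathbf 1_{p\le z}$. For $\Re s_i>0$, the factor at $p$ is

$$1+\frac{c_p}p+O\Big(\frac{|x_1-u_1|+|x_2-u_2|}{p^2}\Big),\tag{24}$$

where

$$c_p=\lambda_f(p)\lambda_g(p)(x_1-u_1)(x_2-u_2)+(x_1-u_1)(\lambda_f(p^2)x_1-u_1)+(x_2-u_2)(\lambda_g(p^2)x_2-u_2).$$

The product converges absolutely for $\Re s_i>0$. We take $\Re s_1=\Re s_2=1/a$ in (23).

*Upper bounds.* For $p\le z$ we have $|x_i-u_i|\ll\min\big(1,(|s_i|+|w_i|/\log z)\log p\big)$. So these primes contribute at most

$$\Theta=\prod_{i=1}^2(2+|s_i|\log z+|w_i|)^C.$$

For $f=g$, apply Lemma 2.1 to the primes $p>z$. After enlarging $C$, we obtain

$$|\mathcal E_{f,f}|\ll\Big(1+\frac1{|s_1+s_2|\log z}\Big)\Theta.\tag{25}$$

For $j>J$ we have $\widetilde W(s)\ll_AU_j\langle sU_j\rangle^{-A}$ for every $A$. Since $\log z\le U_j$, the integral (23) is

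$$\ll1+\frac{U_j}{\log z}\log\Big(2+\frac a{U_j}\Big)\ll j\kappa_j.$$

For $W=W_J^1$ we have $\int|W|\ll a$, and $\int|W^{(n)}|\ll_na^{-1}U_J^{2-n}$ for $n\ge2$. Therefore

$$\widetilde W(s)\ll_Aa\langle as\rangle^{-2}\langle sU_J\rangle^{-A}.\tag{26}$$

As $|s_1+s_2|\ge2/a$, the integral (23) is $\ll a/\log z_J=10e^{1.01J}$.

For $W=W_J^0$ we use $\widetilde W(s)\ll_{A,J}a\langle as\rangle^{-A}$. This completes the proof of (21).

*Limits.* Take $j=J$ and $\iota=1$. Write $s_i=\sigma_i/a$ and $\theta=(\log z)/a=e^{-1.01J}/10$. For all $f,g$, the primes $p>z$ contribute $O_J(1)$ to $\mathcal E_{f,g}$. So (26) allows dominated convergence in (23).

Fix $\sigma_i$ and $w_i$. The coefficients of $\lambda_f(p)\lambda_g(p)$, $\lambda_f(p^2)$ and $\lambda_g(p^2)$ in $c_p$ are then fixed piecewise smooth functions of $\xi=(\log p)/a$. They are $O(\xi)$ near $0$ and decay exponentially at infinity. If $f\ne g$, it follows from (2) that these three terms contribute $o(1)$ to $\sum c_p/p$.

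The errors in (24), and the sum of $|c_p|^2/p^2$, also tend to $0$. Applying the prime number theorem to the remaining terms $u_i^2-x_iu_i$ gives

$$\mathcal E_{f,g}\longrightarrow E(\sigma_1,w_1)E(\sigma_2,w_2),\qquad E(\sigma,w)=\exp\int_0^1\big(e^{-2w\xi}-e^{-(\theta\sigma+w)\xi}\big)\frac{d\xi}\xi.$$

The same computation with a single form gives the limit $E(\sigma,w)$. So (22) holds with

$$\mu=\frac1{2\pi i}\int\!\!\int_{(1)}E(\sigma,w)\,e^\sigma\,\widetilde W_*(\sigma)\,d\sigma\,d\nu_J(w),$$

where $W_*(\xi)=W_J^1(a\xi)$ does not depend on $X$.

It remains to bound $\mu$ from below. We have $|E|\ll(2+\theta|\sigma|+|w|)^C$, and $E(\sigma,0)=1+O(\theta|\sigma|)$ when $\theta|\sigma|\le1$. By (26) and Mellin inversion,

$$\mu=W_*(1)+O\big(\theta\log(1/\theta)+e^{-\kappa_J}\big).$$

Since $W_*(1)=1$ and $J$ is large, $\mu\ge1/2$. ∎

### 4.4 Treatment of the exceptional discriminants

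**Proposition 4.3** *For each $f\in\mathcal F$, we have $\operatorname{Av}(\mathbf 1_{\mathcal V}|Y_f|)\ll e^{-0.12J}$.*

*Proof.* We omit $f$ from the notation. Put

$$Y'=e^{-0.505J}|Y|,\qquad R_j=e^{-j/100}\big(|F_j^0|+|F_j^1|\big)|B_j|.$$

By (21), these functions have mean square $O(1)$. By Cauchy–Schwarz, the set $\mathcal B$ of Lemma 4.1 contributes $\ll e^{-0.495J}$ to the average, and any set of probability $o(1)$ contributes $o(1)$.

Let $d\in\mathcal V\setminus\mathcal B$, and multiply (15) by $B_J$. By (16) and (18), outside a set of probability $o(1)$ the last term is $\ll a^{-1}a^{0.41}a^{0.51}=o(1)$. By (21), the term containing $F_J^0$ is also $o(1)$ outside such a set.

Consider the term with $j=J+m$. We have $|c_{f,d}|\le U_j$, and $|B_J|\le3|B_j|M_J/M_j$ by Lemma 4.1. By (19), this term is at most

$$4R_j\exp\big(-0.99j+0.505m+|\Pi_j|\big)=4e^{0.505J}R_j\,e^{|\Pi_j|-t_m},\qquad t_m=1.495J+0.485m.$$

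For non-negative numbers, $y\le\sum y_j$ implies $y\le\sum\min(y,y_j)$. So, outside the discarded sets,

$$|Y|\le o(1)+e^{0.505J}\sum_{J<j\le j_1}(Y'+4R_j)\min\big(1,e^{|\Pi_j|-t_{j-J}}\big).\tag{27}$$

Let $r=4J/5$. This is an integer smaller than every $t_m$. Since $x^re^{-x}$ decreases for $x\ge r$,

$$\min(1,e^{x-t_m})\le e^{r-t_m}+(x/t_m)^r\qquad(x\ge0).$$

We have $z_J^{2r}\le X/Q^2$. So (6) and (20) show that the root mean square of the minimum in (27) is

$$\ll e^{-0.695J-0.485m}+\Big(\frac{1.632\,Jm}{e\,t_m^2}\Big)^{2J/5}.$$

By the arithmetic–geometric mean inequality, $t_m^2\ge2.9Jm$. Also $2.9Jm/t_m^2\le13J/m$, and $1.632/(2.9e)<e^{-1.57}$. The second term is therefore at most

$$e^{-0.628J}\min(1,13J/m)^2.$$

The sum over $m$ of both terms is $\ll Je^{-0.628J}$. Applying Cauchy–Schwarz to each term of (27), we get

$$\operatorname{Av}(\mathbf 1_{\mathcal V}|Y|)\ll Je^{-0.123J}+e^{-0.495J}+o(1)\ll e^{-0.12J}.\qquad∎$$

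We can now finish the proof. Put $\overline Y=k^{-1}\sum_{f\in\mathcal F}Y_f$. By (21) and (22),

$$\operatorname{Av}(\overline Y-\mu)^2\le k^{-2}\sum_f\operatorname{Av}Y_f^2+o(1)\ll e^{1.01J}/k.$$

Since $\mu\ge1/2$, every $d$ satisfies $|\overline Y-\mu|\ge1/4$ or $\overline Y\ge1/4$. Hence, by Proposition 4.3,

$$\Pr(\mathcal V)\le16\operatorname{Av}(\overline Y-\mu)^2+4\operatorname{Av}(\mathbf 1_{\mathcal V}|\overline Y|)\ll\frac{e^{1.01J}}k+e^{-0.12J}.$$

As $J=\frac78\log k+O(1)$, both terms are $\ll k^{-1/10}$. This proves Theorem 1.3, and with it Theorem 1.2.

## 5 Consequences

### 5.1 The twists of $J_0(q)$

We prove Theorem 1.4. There are $g=\dim J_0(q)$ newforms of level $q$, and each sign is taken by $(\frac12+o(1))g$ of them as $q\to\infty$. For $q\nmid d$, twisting multiplies every sign by $\chi_d(-q)$. The $d$ divisible by $q$ have density $O(1/q)$.

By a theorem of Serre [Se], for each fixed $k_0$ only $o(g)$ of these forms have a coefficient field of degree at most $k_0$. Apply Theorem 1.2 to the others, with $S$ empty. The number of $f$ for which $r(f,d)$ is odd and at least $3$ then has upper mean value over $d$ at most $(Ck_0^{-1/10}+o(1))g$.

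Choose $k_0$ large in terms of $\epsilon$. Markov's inequality gives the first assertion.

Finally, $J_0(q)^{(d)}$ is isogenous to the product of the $A_f^{(d)}$ over the Galois orbits of newforms. Each orbit with $r(f,d)=1$ contributes its cardinality to the rank. This gives the second assertion. ∎

### 5.2 Simultaneous simple zeros

We prove Theorem 1.5. Let $\chi$ be the given character. Let $S$ be the set of odd primes dividing one of the levels, and put $\eta_p=\chi(p)$.

Restrict to those $d\in\mathcal D$ with $\chi_d(-1)=\chi(-1)$ and $d\equiv d_0\pmod 8$. Here $d_0\in\{1,5\}$ is chosen so that $\chi_d(2)=\chi(2)$ if some level is even. These $d$ have density $1/12$ in $\mathcal D$, and they give all $n$ twists the sign $-1$.

By Theorem 1.2, the set of these $d$ for which some $r(f_i,d)\ge3$ has upper density at most $nC(C'n^{10})^{-1/10}$. This is less than $1/12$ when $C'$ is large enough. ∎

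# References

[BFH] D. BUMP, S. FRIEDBERG and J. HOFFSTEIN. — *Nonvanishing theorems for L-functions of modular forms and their derivatives*, Invent. Math. 102 (1990), 543–618.

[Br] A. BRUMER. — *The rank of $J_0(N)$*, Astérisque 228 (1995), 41–68.

[Ch] G. CHINTA. — *Analytic ranks of elliptic curves over cyclotomic fields*, J. reine angew. Math. 544 (2002), 13–24.

[Go] D. GOLDFELD. — *Conjectures on elliptic curves over quadratic fields*, Lecture Notes in Math. 751 (1979), 108–118.

[GZ] B. GROSS and D. ZAGIER. — *Heegner points and derivatives of L-series*, Invent. Math. 84 (1986), 225–320.

[Ha] A. J. HARPER. — *Sharp conditional bounds for moments of the Riemann zeta function*, arXiv:1305.4618.

[HB] D. R. HEATH-BROWN. — *The average analytic rank of elliptic curves*, Duke Math. J. 122 (2004), 591–623.

[IK] H. IWANIEC and E. KOWALSKI. — *Analytic Number Theory*, AMS Colloquium Publications 53 (2004).

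[KL] V. A. KOLYVAGIN and D. Yu. LOGACHEV. — *Finiteness of Sha over totally real fields*, Math. USSR Izvestiya 39 (1992), 829–853.

[KMSS] S. KUMAR, K. MALLESHAM, P. SHARMA and S. K. SINGH. — *Moments of derivatives of modular L-functions*, Q. J. Math. 75 (2024).

[KMV] E. KOWALSKI, P. MICHEL and J. VANDERKAM. — *Non-vanishing of high derivatives of automorphic L-functions at the center of the critical strip*, J. reine angew. Math. 526 (2000), 1–34.

[Li] X. LI. — *Moments of quadratic twists of modular L-functions*, Invent. Math. 237 (2024), 697–733.

[MM] M. R. MURTY and V. K. MURTY. — *Mean values of derivatives of modular L-series*, Ann. of Math. 133 (1991), 447–475.

[OA1] OPENAI. — *Goldfeld's analytic density conjecture and the 2-converse for elliptic curves*, preprint (2026), github.com/openai/math.

[OA2] OPENAI. — *The mean analytic rank of quadratic twists of elliptic curves*, preprint (2026), github.com/openai/math.

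[PP] A. PERELLI and J. POMYKAŁA. — *Averages of twisted elliptic L-functions*, Acta Arith. 80 (1997), 149–163.

[Ro] D. ROHRLICH. — *On L-functions of elliptic curves and cyclotomic towers*, Invent. Math. 75 (1984), 409–423.

[RS] M. RADZIWIŁŁ and K. SOUNDARARAJAN. — *Moments and distribution of central L-values of quadratic twists of elliptic curves*, Invent. Math. 202 (2015), 1029–1068.

[Se] J.-P. SERRE. — *Répartition asymptotique des valeurs propres de l'opérateur de Hecke $T_p$*, J. Amer. Math. Soc. 10 (1997), 75–102.

[Sm] A. SMITH. — *The Birch and Swinnerton-Dyer conjecture implies Goldfeld's conjecture*, arXiv:2503.17619.

[So] K. SOUNDARARAJAN. — *Nonvanishing of quadratic Dirichlet L-functions at $s=\frac12$*, Ann. of Math. 152 (2000), 447–488.

[SY] K. SOUNDARARAJAN and M. P. YOUNG. — *The second moment of quadratic twists of modular L-functions*, J. Eur. Math. Soc. 12 (2010), 1097–1116.

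[Zh] Z. ZHOU. — *Moment of derivatives of quadratic twists of modular L-functions*, arXiv:2503.14680.
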